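\documentclass[a4paper]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Que}[Thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Algebraic models of open manifolds\\ with a compact group action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compact Lie group. We study which noncompact $G$-manifolds are equivariantly diffeomorphic to nonsingular real algebraic $G$-varieties. We define a relation of anchored cobordism between compact $G$-manifolds with boundary, and we show that the interior of such a manifold $W$ has an algebraic model exactly when $W$ is anchored cobordant to a manifold whose interior has one. It follows that a model exists whenever every slice type of $W$ occurs on its boundary. This is an equivariant form of the Akbulut--King characterization of noncompact nonsingular real algebraic sets. In particular, $M\times\R$ has an algebraic model for every closed $G$-manifold $M$, with no restriction on the group or on the action.
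\end{abstract}


\section{The equivariant realization problem: state of the art}

Without a group action, the smooth manifolds underlying nonsingular real algebraic sets are known. Nash \cite{Na} and Tognoli \cite{To} proved that every closed manifold occurs. In 1981, Akbulut and King \cite{AK} treated the noncompact case: a manifold occurs if and only if it is the interior of a compact manifold with boundary.

Now let a compact Lie group $G$ act. A \emph{$G$-variety} is an invariant real algebraic subset of an orthogonal representation of $G$. An \emph{algebraic model} of a $G$-manifold is a nonsingular $G$-variety equivariantly diffeomorphic to it. The search for such models goes back to Palais \cite{Pa}. For closed manifolds, the basic result is due to Dovermann, Masuda and Petrie \cite{DMP,DM}: a closed $G$-manifold has an algebraic model as soon as it is equivariantly cobordant to one that does. To apply it, one needs algebraic representatives of equivariant cobordism classes. These have been found under restrictions on the group or on the action, for instance for semifree actions and for products of a group of odd order with a $2$-torus \cite{DM,DMS}.

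Noncompact manifolds were part of the subject from the start, because of the question of which groups act without fixed points on a variety diffeomorphic to $\R^n$. Petrie and Randall \cite{PR} found a necessary condition, and the Fixed Point Conjecture predicts that these groups are the ones which act smoothly on a disk without fixed points. Such algebraic actions were constructed for particular groups, among them the icosahedral group \cite{DMP} and the relevant abelian groups of odd order \cite{DKS}.

On a nonsingular $G$-variety, the squared norm is proper and has finitely many critical values. Hence the variety is the interior of a compact $G$-manifold, and the general problem is the following.

\vspace{1em}
\noindent\textsl{Open realization problem:} \textit{For which compact $G$-manifolds with boundary does the interior have an algebraic model?}
\vspace{1em}

Kawakami \cite{Ka} showed that such an interior always carries an affine Nash $G$-manifold structure. For algebraic models, we know of no earlier counterpart of the Akbulut--King theorem for general compact groups. Nor do we know of an earlier answer for the cylinder $M\times\R$ over an arbitrary closed $G$-manifold $M$.


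\section{The results}

We give a cobordism criterion for the open realization problem, valid for every $G$. We deduce that the answer is affirmative whenever all the local types of the action are visible at infinity. No computation of equivariant cobordism groups is needed.

Manifolds and actions are smooth, manifolds have pure dimension, and subgroups are closed. The empty set counts as a nonsingular $G$-variety. We write $N^H$ for the fixed set of $H$ in $N$, and $N_{(H)}$ for the set of points whose isotropy group is conjugate to $H$. A \emph{domain} in a $G$-manifold is a compact invariant submanifold of codimension $0$, possibly with boundary. Corners created by products and gluings are rounded. We refer to \cite{BCR} for real algebraic geometry, and to \cite{Br} for slices, invariant collars, tubular neighborhoods and equivariant embeddings.

\begin{Def}\label{def:anchored}
Let $W$ and $W'$ be compact $G$-manifolds of dimension $n$, possibly with boundary. We say that $W$ is \emph{anchored cobordant to $W'$} if there is a compact $G$-manifold $Z$ of dimension $n+1$ such that:
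\begin{itemize}
\item[(i)] $W$ and $W'$ are disjoint domains in $\partial Z$;
\item[(ii)] if $J:=\partial Z\setminus\Int(W\cup W')$, then, for every subgroup $H$, every connected component of $J^H$ meets $\partial W$.
\end{itemize}
\end{Def}

The relation is reflexive, as one sees by taking $Z=W\times[0,1]$. It is not symmetric. If $W$ is closed, then (ii) forces $J=\emptyset$, and we recover ordinary equivariant cobordism. Our main theorem therefore contains the cobordism theorem recalled above.

\begin{Thm}\label{thm:main}
The interior of a compact $G$-manifold $W$ has an algebraic model if and only if $W$ is anchored cobordant to a compact $G$-manifold, possibly empty, whose interior has an algebraic model.
\end{Thm}

Let us indicate where the difficulty lies. The double of $W$ bounds, so it has an algebraic model, in which $\partial W$ can be made algebraic. Removing $\partial W$ leaves two copies of $\Int W$, and one cannot discard a connected component of an irreducible algebraic set. One would like instead to remove an algebraic spine of the unwanted half. For $W=M\times[0,1]$, however, the obvious spine is $M$, and making it algebraic is the closed realization problem itself.

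We keep the unwanted half, cut it into equivariant cells, and join these cells one at a time to $\Int W$ in a way that does not change its diffeomorphism type. The idea of cutting a manifold into balls by closed hypersurfaces and then connecting the balls is taken from the construction of spines in \cite{AK}. Here the cutting has to respect the orbit types, and the joining is done by an affine modification in the sense of \cite{KZ}.

An \emph{arrangement} in a closed $G$-manifold is a finite family of compact invariant smooth hypersurfaces without boundary, its \emph{walls}, in general position: at each point, the conormal lines of the walls through that point are independent. Theorem \ref{thm:main} follows from the next two statements.

\begin{Thm}\label{thm:embed}
Suppose that $W$ is anchored cobordant to a compact $G$-manifold whose interior has an algebraic model. Then there are a compact nonsingular $G$-variety $X$ and an algebraic subset $A$ of $X$ with the following property:
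\begin{itemize}
\item[$(\ast)$] $A$ is the union of the walls of an arrangement, $W$ is a domain in $X\setminus A$, and $W$ meets every connected component of $(X\setminus A)^H$ for every subgroup $H$.
\end{itemize}
\end{Thm}

\begin{Thm}\label{thm:domain}
Let $X$ be a compact nonsingular $G$-variety and let $A$ be an algebraic subset of $X$. If $W$ satisfies $(\ast)$, then $\Int W$ has an algebraic model which is equivariantly birational to $X$.
\end{Thm}

We turn to the applications. The \emph{slice type} of a point $x\in W$ is the conjugacy class of the pair formed by the isotropy group $G_x$ and its representation on $T_xW/T_x(Gx)$. The same definition is used when $x\in\partial W$.

\begin{Thm}\label{thm:slice}
If every slice type of a compact $G$-manifold $W$ occurs at a point of $\partial W$, then $W$ is anchored cobordant to the empty set.

Consequently, a $G$-manifold without boundary, each of whose slice types occurs outside every compact subset, has an algebraic model if and only if it is the interior of a compact $G$-manifold.
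\end{Thm}

For the trivial group, the hypothesis of the second assertion holds for every noncompact manifold, and we obtain the theorem of Akbulut and King.

\begin{Cor}\label{cor:stable}
Let $G$ be any compact Lie group.
\begin{itemize}
\item[$(\mathrm{i})$] For every compact $G$-manifold $W$, the product $\Int W\times\R$, with the trivial action on $\R$, has an algebraic model. In particular, so does $M\times\R$ for every closed $G$-manifold $M$.
\item[$(\mathrm{ii})$] Every closed $G$-manifold has an algebraic model after the removal of finitely many orbits.
\end{itemize}
\end{Cor}

Point (i), applied to disks, realizes every smooth disk action up to a factor $\R$. This includes the statement of the Fixed Point Conjecture.

\begin{Cor}\label{cor:fixed}
There is a nonsingular $G$-variety without fixed points which is diffeomorphic to some $\R^n$ if and only if $G$ acts smoothly on some disk without fixed points.
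\end{Cor}

The groups in question were determined by Oliver \cite{Ol1,Ol2}.

Our results do not decide which closed $G$-manifolds have algebraic models. Corollary \ref{cor:stable} (ii) suggests an intermediate question.

\begin{Que}
Is every closed $G$-manifold equivariantly homeomorphic to a $G$-variety with finitely many singular orbits?
\end{Que}


\section{Proofs of the results}

The first subsection proves Theorem \ref{thm:embed}. The second, which contains the main constructions, proves Theorems \ref{thm:domain} and \ref{thm:main}. The third treats the applications.

We use three elementary facts throughout. First, an invariant smooth function can be approximated by invariant polynomials, in any $C^r$ norm on a compact set, by the Weierstrass theorem and averaging. Second, the ideal of a $G$-variety is generated by the components of an equivariant polynomial map $p$ into a representation, so the variety is the zero set of the invariant polynomial $|p|^2$. Third, orbits in a representation are algebraic sets, because invariant polynomials separate them, and they are nonsingular by homogeneity.

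\subsection{Proof of Theorem \ref{thm:embed}}

\begin{Lem}\label{lem:compactify}
Every nonsingular $G$-variety is equivariantly diffeomorphic to $Y\setminus A$, where $Y$ is a compact nonsingular $G$-variety and $A$ is an algebraic subset which is the union of the walls of an arrangement.
\end{Lem}

\begin{proof}
Let the given variety lie in the representation $E$, and take its Zariski closure in $\mathbb{P}(E\oplus\R)$. Resolve the singularities of this closure, and then principalize the ideal of the hyperplane at infinity. By the functorial form of Hironaka's theorems \cite[Chapter 3]{Ko}, this can be done by blowing up invariant centers, without changing the real points at finite distance. The divisor at infinity now has simple normal crossings.

If $n$ is the dimension, blow up in turn the locus where $n$ of its branches meet, the strict transform of the locus where $n-1$ branches meet, and so on down to two. The final strict transforms of the divisor, and of the exceptional divisor of each stage, are smooth, invariant and in general position.

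Let $Y$ be the real locus of the resulting variety. It lies equivariantly in a product of projective spaces of representations, because all the centers are invariant. Sending a line to the orthogonal projection onto it makes $Y$ a $G$-variety.
\end{proof}

The following argument is an equivariant and relative version of Tognoli's proof; compare \cite{To,AKrel,DM}. We give the details because the set at infinity must remain algebraic.

\begin{proof}[Proof of Theorem \ref{thm:embed}]
\textit{Step I.} Let $W'$, $Z$ and $J$ be as in Definition \ref{def:anchored}, and apply Lemma \ref{lem:compactify} to a model of $\Int W'$. We may write
\[
Y\setminus A=W'\cup\big(\partial W'\times[0,\infty)\big).
\]
Glue $Z$ to $Y\times[0,1]$ along $W'=W'\times\{1\}$. This gives a cobordism from $Y$ to the closed $G$-manifold
\[
Y_1:=(Y\setminus\Int W')\cup J\cup W.
\]
By Definition \ref{def:anchored} (ii), every component of every $(Y_1\setminus A)^H$ meets $W$. It is therefore enough to find an algebraic model of $Y_1$ in which $A$ is algebraic.

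Let $M$ be the double of this cobordism. Regard the unit circle $S^1\subset\R^2$ as the double of $[0,1]$, with $0$ corresponding to $b=(-1,0)$. Then $M$ contains a neighborhood in $Y\times S^1$ of the algebraic set
\[
L:=(Y\times\{b\})\cup(A\times S^1).
\]
Embed $M$ equivariantly in a representation $E$ containing $Y\times S^1$, so that $M$ and $Y\times S^1$ coincide near $L$. To do so, extend the inclusion from a neighborhood of $L$ to an equivariant map on $M$, and add the coordinates $(\chi\iota,\chi)$. Here $\iota$ is any equivariant embedding of $M$, and $\chi\geq0$ is invariant and vanishes exactly on a small closed neighborhood of $L$.

\textit{Step II.} Let $p$ generate the ideal of $Y\times S^1$ in $E$, and put $h_0:=|p|^2$. Patch $h_0$ with the squared distance from $M$. We obtain an invariant smooth function $h$ on $E$, equal to $h_0$ near $L$, such that, for $x\in M$, the gradient $\nabla h(x)$ vanishes and $\Hess h(x)$ is positive semidefinite with kernel $T_xM$.

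Let $\Gamma\subset\Sym(E)$ be the Grassmannian of orthogonal projections whose rank is the codimension of $M$. Let $\gamma:M\to\Gamma$ assign to each point the projection onto the normal space. For an invariant function $f$ on $E$, consider the section
\[
s_f(x,\pi):=\big((1-\pi)\Hess f(x)\,\pi,\ \pi\nabla f(x)\big)
\]
of the vector bundle $\operatorname{Hom}(\im\pi,\ker\pi)\oplus\im\pi$ over $E\times\Gamma$.

The section $s_h$ vanishes on the graph of $\gamma$, and it is transverse to zero there. Indeed, its derivative in a direction $\beta\in T_\pi\Gamma=\operatorname{Hom}(\im\pi,\ker\pi)$ is $(-\beta\Hess h(x)|_{\im\pi},0)$, while the derivative of its second component with respect to $x$ is onto. By a dimension count, $s_h$ has no other zeros near the graph.

Let $k$ be an invariant polynomial with zero set $L$. The function $(h-h_0)/k^3$ is smooth. Approximating it, we find an invariant polynomial $f$ which is $C^3$-close to $h$ near $M$ and has the same $2$-jet as $h$ along $L$. The $G$-variety $V:=s_f^{-1}(0)$ then has a compact open invariant subset $M'$, which is a manifold $C^1$-close to the graph of $\gamma$. Along $M'$, the regular section $s_f$ is transverse to zero.

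The manifold $M'$ contains the graph of $\gamma|_L$. This restriction is regular, since it comes from the Gauss map of $Y\times S^1$. Identify $M$ with $M'$ by the projection of an invariant tubular neighborhood of the graph of $\gamma$. Then $Y=Y\times\{b\}$ and $A\times S^1$ become algebraic subsets of $V$.

\textit{Step III.} Let $g_0$ be the second coordinate of $\R^2$, viewed as an invariant linear function on $E\oplus\Sym(E)$. It vanishes on $Y$, with nonzero differential on $M'$. Choose an invariant smooth function $g$ on $E\oplus\Sym(E)$ such that $g=g_0$ near $Y$, $g=1$ on $V\setminus M'$, and $g|_{M'}$ has the regular zero set $Y\sqcup Y_1$.

Choose an invariant polynomial $m\geq0$ with zero set $Y$, and a radius $r$, such that $|z|<r$ on $M'$ and $m(z)\geq1$ for $|z|\geq r$. The last inequality can be achieved by multiplying by a power of $1+|z|^2$; see \cite[Proposition 2.6.2]{BCR}. Approximate $(g-g_0)/m$ in the $C^1$ norm on $\{|z|\leq2r\}$ by an invariant polynomial $P$, and set
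\[
g':=g_0+m\cdot\big(P+(|z|/r)^{2l}\big).
\]
For large $l$, this polynomial is $C^1$-close to $g$ on $M'$, vanishes on $Y$, and is positive on $V\setminus M'$. Thus $V\cap\{g'=0\}$ is a nonsingular algebraic set $Y\sqcup X$, where $X$ is $C^1$-close to $Y_1$.

The irreducible components of a nonsingular algebraic set are pairwise disjoint, and $Y$ is a union of some of them. Hence $X$ is a nonsingular $G$-variety. Take an invariant bicollar of $Y_1$ whose lines follow the factor $S^1$ near $A\times S^1$. Sliding along these lines gives an equivariant diffeomorphism $Y_1\to X$. It carries $A$ onto the algebraic set $X\cap(A\times S^1)$, as required.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:domain} and \ref{thm:main}}

Throughout this subsection, $X$ is a compact nonsingular $G$-variety of dimension $n$. A \emph{chamber} of an arrangement is the union of the $G$-translates of a connected component of the complement of the walls. There are finitely many chambers. A \emph{cell of type $(H)$} is a chamber equivariantly diffeomorphic to $G\times_HV$ for some representation $V$ of $H$. A wall is \emph{polynomial} if it is the zero set in $X$ of an invariant polynomial whose restriction to $X$ has $0$ as a regular value.

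We need four lemmas. The first lets us recognize open sets by means of flows, without assuming that their frontier is smooth.

\begin{Lem}\label{lem:flow}
Let $\zeta$ be a complete invariant vector field on a $G$-manifold $N$, with flow $\varphi_t$. Let $U$ be an invariant open set which meets every trajectory and satisfies $\varphi_t(\ol U)\subset U$ for $t>0$. Then there is an equivariant diffeomorphism $N\to U$ which keeps each point on its trajectory.
\end{Lem}

\begin{proof}
Choose an invariant smooth function $g:N\to[0,1]$ which is positive exactly on $U$ and equals $1$ on $\varphi_1(\ol U)$. Let $\psi_t$ be the flow of $g\zeta$. The two flows agree in forward time on $\varphi_1(U)$. Every $\varphi$-trajectory in $N$, and every $\psi$-trajectory in $U$, enters this set. Hence $\psi_{-t}\circ\varphi_t$ is locally independent of $t$ for large $t$, and it defines a smooth map $N\to U$. Its inverse is defined in the same way by $\varphi_{-t}\circ\psi_t$.
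\end{proof}

The next lemma covers a compact part of one orbit type by cells, while preserving the chambers that do not meet that part.

\begin{Lem}\label{lem:cover}
Let $\D$ be an arrangement in $X$ and let $P$ be a union of chambers. Suppose that $S:=\ol P\cap X_{(H)}$ is compact. Then there are finitely many invariant polynomials $q_v$ such that, with $R:=\bigcup_v\{x\in X \mid q_v(x)\geq0\}$, the following hold:
\begin{itemize}
\item[$(\mathrm{i})$] $S\subset\Int R$, and the sets $\{q_v=0\}$ are polynomial walls which form with $\D$ an arrangement $\D'$;
\item[$(\mathrm{ii})$] every chamber of $\D'$ contained in $R$ is a cell;
\item[$(\mathrm{iii})$] there is an equivariant diffeomorphism $X\setminus S\to X\setminus R$ which keeps each point on its trajectory under an invariant vector field tangent to the walls of $\D$.
\end{itemize}
\end{Lem}

\begin{proof}
We may assume $S\neq\emptyset$. We first construct Lipschitz functions and vector fields that control their level sets, and then we pass to polynomials.

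For a locally Lipschitz function $f$ and a smooth vector field $\xi$, we say that $\xi f>0$ \emph{near} a set if each point of the set has a neighborhood on which $\xi f$ is almost everywhere at least some positive constant. In that case $f$ increases strictly along the trajectories in those neighborhoods. The condition is preserved when vector fields are patched by a partition of unity.

\textit{Step I: the walls near the orbit type.} Put $F:=X_{(H)}$ and $B:=F/G$. The components of $B$ are manifolds of dimension at most $n$. Let $x\in F$ have isotropy group $H$. Call a wall through $x$ \emph{even} if $H$ acts trivially on its conormal line, and \emph{odd} otherwise. An odd wall contains the component of $F$ through $x$. The even walls are jointly transverse to $F$, because $(T_xX)^H\subset T_xF$. They therefore induce hypersurfaces in general position in $B$. Locally, $\ol P$ is a union of closed orthants. It follows that $K:=S/G$ is a union of closures of components of the complement of these hypersurfaces.

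Choose an invariant linear connection on $X$ for which the walls are totally geodesic, by patching flat connections in adapted charts and averaging. Let $\nu$ be an invariant complement of $TF$ in $TX|_F$. The fiber $\nu_x$ has no nonzero $H$-fixed vector, so it is tangent to the even walls. The exponential map gives a tubular neighborhood of $F$ in which even walls are unions of fibers of $\nu$, and odd walls are hyperplane subbundles.

Give $\nu$ an invariant metric for which the normals of the odd walls are orthogonal, and write $\rho:=|w|^2$ for $w\in\nu$. Over a contractible open subset $U$ of $B$, there is then an isometric trivialization
\begin{equation}\label{eq:triv}
\nu|_U=G\times_H(U\times V')
\end{equation}
in which the odd walls correspond to fixed hyperplanes of the $H$-representation $V'$.

Triangulate $B$ so that every closed simplex is smoothly embedded and the induced hypersurfaces are subcomplexes. This is Whitehead's triangulation theorem in its form for manifolds with corners; see \cite{Mu,Jo}. Then $K$ is a finite subcomplex. After a barycentric subdivision it is full, that is, it contains every simplex whose vertices it contains. Let $t_u$ be the barycentric coordinate of a vertex $u$, viewed also as a function on $\nu$. In the rest of the proof, $v$ denotes a vertex of $K$, and $s:=\sum_vt_v$.

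After rescaling the metric, the compact closure of
\[
T:=\{s>0,\ \rho<1\}
\]
lies in the tubular neighborhood just described. We regard $T$ as an open subset of $X$. Put $\kappa:=1/(2n+2)$ and define invariant Lipschitz functions on $X$ by
\[
f_v:=\max(t_v-\rho,0)-\kappa\ \text{ on }T,\qquad f_v:=-\kappa\ \text{ outside }T.
\]
On $S$ we have $\max_vf_v\geq\kappa$. For a nonempty set $\sigma$ of vertices of $K$, put
\[
Q_\sigma:=\{f_v\geq0\text{ for }v\in\sigma,\ \ f_v\leq0\text{ for }v\notin\sigma\}.
\]
This compact set is empty unless $\sigma$ spans a simplex.

\textit{Step II: a vector field for each simplex.} Let $\sigma$ be a simplex of $K$, with barycenter $b$ and open star $U=\{t_v>0\text{ for }v\in\sigma\}$ in $B$. Put $\delta:=\sum_u(t_u-t_u(b))^2$. Fix a chart centered at $b$ in which the induced hypersurfaces are coordinate hyperplanes. We claim that there is a smooth vector field $\eta$ on $U$, tangent to these hypersurfaces and equal near $b$ to the Euler field of the chart, such that
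\begin{equation}\label{eq:eta}
\big|\eta t_u-(t_u-t_u(b))\big|<\kappa/2\ \text{ a.e.\ for every }u,\qquad
\eta\delta>0\ \text{ near }U\setminus\{b\}.
\end{equation}

It suffices to construct $\eta$ locally. In the affine coordinates of a top-dimensional simplex containing $b$, the Euler field is $(x-b)+O(|x-b|^2)$. So it satisfies \eqref{eq:eta} on a small neighborhood of $b$. At a point $x\in U\setminus\{b\}$, the smallest closed simplex containing $x$ also contains $b$. The vector $x-b$ is tangent to that simplex, and hence to all the hypersurfaces through $x$. In each adjacent top-dimensional simplex, the derivatives of $t_u$ and $\delta$ along it are $t_u(x)-t_u(b)$ and $2\delta(x)$. Its constant extension in an adapted chart therefore satisfies \eqref{eq:eta} around $x$. This proves the claim.

Let $T_\sigma$ be the part of $T$ over $U$; it contains $Q_\sigma$. Let $o_\sigma\subset F$ be the orbit over $b$. Using \eqref{eq:triv}, define on $T_\sigma$ the invariant field
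\[
\xi_\sigma:=\eta+\tfrac12\,w\,\partial_w,
\]
where $w\,\partial_w$ is the Euler field of the fibers. It is tangent to the walls of $\D$, and $\xi_\sigma\rho=\rho$. Therefore
\begin{equation}\label{eq:lyap}
\xi_\sigma(\delta+\rho)>0\ \text{ near }T_\sigma\setminus o_\sigma.
\end{equation}
Where $f_v=0$, we have $t_v-\rho=\kappa$. By \eqref{eq:eta}, around such a point $\xi_\sigma f_v$ differs from $\kappa-t_v(b)$ by less than $3\kappa/4$. Now $t_v(b)\geq2\kappa$ for $v\in\sigma$, and $t_v(b)=0$ otherwise. Hence, near $Q_\sigma\cap\{f_v=0\}$,
\begin{equation}\label{eq:signs}
\xi_\sigma f_v<0\ \text{ if }v\in\sigma,\qquad \xi_\sigma f_v>0\ \text{ if }v\notin\sigma.
\end{equation}
On $o_\sigma$, all the inequalities defining $Q_\sigma$ are strict.

\textit{Step III: a vector field pointing away from $S$.} Since $K$ is full, the function $\lambda:=1-s+\rho$ on $T$ vanishes exactly on $S$. We claim that there is an invariant field $\zeta$ on $T\setminus S$, tangent to the walls of $\D$, such that
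\begin{equation}\label{eq:zeta}
\zeta\lambda>0\ \text{ near }T\setminus S,\qquad \zeta f_v<0\ \text{ near }\{f_v=0\}\setminus S.
\end{equation}

Again the problem is local. Around an orbit with $\rho>0$, take $w\,\partial_w$. An orbit with $\rho=0$ is a point $x\in B$ with $0<s(x)<1$. The smallest simplex containing $x$ has a vertex $u\notin K$. The derivatives of $s$ and $t_v$ along $u-x$ are $-s(x)$ and $-t_v(x)$, and $t_v(x)=\kappa$ if $f_v(x)=0$. Extend this vector as in Step II, and lift it by a trivialization \eqref{eq:triv}. An invariant partition of unity now gives $\zeta$.

\textit{Step IV: passage to polynomials.} Consider the inequalities \eqref{eq:signs}, together with the inequalities $\zeta f_v<0$ near the compact sets $\{f_v=0=\max_{v'}f_{v'}\}$. They are finite in number, and they hold with uniform bounds on compact invariant neighborhoods of the sets involved.

Mollify $f_v$ in charts and patch by a partition of unity. The derivative of the result along a fixed smooth field differs from a local average of the derivative of $f_v$ by a uniformly small term. The inequalities therefore survive. They also survive averaging over $G$ and $C^1$ approximation. We obtain invariant polynomials $q_v$, as uniformly close to the $f_v$ as we wish, satisfying the same inequalities on fixed neighborhoods.

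Define $Q'_\sigma$ as $Q_\sigma$, with $q_v$ in place of $f_v$, and define $Q^\circ_\sigma$ by the corresponding strict inequalities. By compactness, a close enough approximation has the following properties:
\begin{itemize}
\item $S\subset\Int R$ and $R\subset T$;
\item $Q'_\sigma$ is empty unless $\sigma$ is a simplex, in which case $o_\sigma\subset Q_\sigma^\circ$ and $Q'_\sigma\subset T_\sigma$;
\item \eqref{eq:signs} holds for $q_v$ on $Q'_\sigma\cap\{q_v=0\}$;
\item $\zeta q_v<0$ on $\{q_v=0=\max_{v'}q_{v'}\}$.
\end{itemize}

\textit{Step V: conclusion.} Let $x\in X$ be such that $I:=\{v\mid q_v(x)=0\}$ is nonempty. For each nonempty $I'\subset I$, the point $x$ lies in $Q'_\sigma$ with $\sigma=I'\cup\{v\mid q_v(x)>0\}$. The vector $\xi_\sigma(x)$ is tangent to the walls of $\D$ through $x$. On it, $dq_v$ is negative for $v\in I'$ and positive for $v\in I\setminus I'$. These vectors and their opposites realize every pattern of signs on $I$. Hence the $dq_v$, $v\in I$, are independent on the intersection of the tangent spaces of those walls. This proves (i).

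A chamber of $\D'$ contained in $R$ lies in some $Q^\circ_\sigma$. By \eqref{eq:signs}, forward trajectories of $-\xi_\sigma$ do not leave $Q_\sigma^\circ$. By \eqref{eq:lyap} and the compactness of $Q'_\sigma$, they converge to $o_\sigma$. Rescale $-\xi_\sigma$ by a positive invariant function so that it is complete on $Q_\sigma^\circ$. Lemma \ref{lem:flow} identifies $Q^\circ_\sigma$ with a small round tube about $o_\sigma$, preserving the walls of $\D$.

Thus $Q_\sigma^\circ\cong G\times_HV$, and the walls correspond to independent $H$-invariant hyperplanes of $V$. Each chamber in it has the form $G\times_{H'}\Omega$, where $\Omega$ is an open orthant for these hyperplanes and $H'$ is its stabilizer in $H$. We have $\Omega\cong(0,\infty)^j\times V''$, with $H'$ acting trivially on the first factor and linearly on the second. This proves (ii).

Finally, rescale and cut off $\zeta$ to obtain a complete invariant field on $X\setminus S$ which is a positive multiple of $\zeta$ near $R\setminus S$. Its forward flow sends $\{\max_vq_v\leq0\}$ into $X\setminus R$. Every trajectory leaves $R$, because $\zeta\lambda>0$ near each compact set $R\cap\{\lambda\geq\varepsilon\}$ with $\varepsilon>0$. Lemma \ref{lem:flow} gives (iii).
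\end{proof}

\begin{Lem}\label{lem:cut}
Let $O$ be a union of chambers of an arrangement in $X$. After adding polynomial walls, one obtains an arrangement with a union of chambers $O'\subset O$ such that:
\begin{itemize}
\item[$(\mathrm{i})$] $O'$ is equivariantly diffeomorphic to $O$ and meets every component of every $O^H$;
\item[$(\mathrm{ii})$] all the chambers outside $O'$ are cells.
\end{itemize}
\end{Lem}

\begin{proof}
Number the orbit types $(H_1),\dots,(H_m)$ of $X$ so that each $X_j:=X_{(H_1)}\cup\dots\cup X_{(H_j)}$ is closed, and put $X_0:=\emptyset$. We construct arrangements $\D_j$ whose chambers fall into three classes: those forming a set $O_j\subset O$ with property (i), some cells, and those forming a set $P_j$ with $\ol{P_j}\cap X_j=\emptyset$. Start with $O_0=O$, and let $P_0$ be the union of the other chambers.

Given $\D_{j-1}$, the set $S=\ol{P_{j-1}}\cap X_{(H_j)}=\ol{P_{j-1}}\cap X_j$ is compact. Apply Lemma \ref{lem:cover} to obtain $\D_j$ and $R$. Put $O_j:=O_{j-1}\setminus R$ and $P_j:=P_{j-1}\setminus R$.

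An old chamber $C$ outside $P_{j-1}$ is disjoint from $S$. The diffeomorphism of Lemma \ref{lem:cover} (iii) maps it onto $C\setminus R$, and keeps each point of $C^H$ in its component of $C^H$. Hence $O_j$ satisfies (i), and what is left of each old cell is a cell. The new chambers in $R$ are cells. Since $S\subset\Int R$, we also have $\ol{P_j}\cap X_j=\emptyset$. At the last step, $P_m$ is empty.
\end{proof}

We now describe how to open a passage through a wall. Let $c$ lie on exactly one wall, and suppose that this wall is polynomial. Let $\mu$ be the normal bundle of the orbit $Gc$ inside the wall, with an invariant metric. A neighborhood of $Gc$ in $X$ has equivariant coordinates $(t,y)\in\R\times\mu$ in which the wall is $\{t=0\}$.

To the complement of the walls we add a copy of $\mu$, as the set $\{t=0\}$ in the new coordinates $(t,u)\in\R\times\mu$ given by
\begin{equation}\label{eq:window}
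y=tu.
\end{equation}
We call this copy the \emph{window at $Gc$}. It is a closed hypersurface in the enlarged manifold, and it joins the chambers on the two sides of the wall. The construction does not depend on the coordinates. Indeed, another choice has locally the form $t'=at$, $y'=\alpha t+\beta y$, with $a$ and $\beta$ invertible along the orbit, and then $u'=(\alpha+\beta u)/a$.

\begin{Lem}\label{lem:half}
Suppose that exactly one side of the wall at $c$ lies in a given cell $C$, and that $C$ has type $(G_c)$. Then the union $C\cup\mu$ of the cell and the window is equivariantly diffeomorphic to $[0,\infty)\times\mu$.
\end{Lem}

\begin{proof}
\textit{Step I.} Put $H:=G_c$. We may assume that $C$ is on the side $t>0$ and that the coordinates are defined for $t^2+|y|^2\leq1$. Define an equivariant open embedding $e:(1,\infty)\times\mu\to C$ by the inversion
\[
e(h,w)=(t,y):=\frac{(h,w)}{h^2+|w|^2}.
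\]
For $a>1$, the set $e([a,\infty)\times\mu)$ is closed in $C$. In the coordinates \eqref{eq:window}, we have $u=w/h$ and $1/h=t(1+|u|^2)$. So $(1/h,u)$ are collar coordinates for the boundary of $C\cup\mu$. It follows that
\[
C\cup\mu\ \cong\ C\setminus e\big((2,\infty)\times\mu\big).
\]

\textit{Step II.} Write $C=G\times_HV$. Then $C_{(H)}/G=V^H$ is a Euclidean space $\R^d$, and $h\mapsto e(h,0)$ defines in it a properly embedded ray for $h\geq5/4$. We claim that a diffeomorphism of $\R^d$ makes this ray a coordinate half-line.

For $d\geq4$, this holds for every properly embedded smooth ray, by general position; see \cite{CKS}. For $d\leq3$, cut $X$ open along the walls. This exhibits $C$ as the interior of a compact $G$-manifold with corners. Each isotropy group acts trivially on the corner coordinates, so this manifold has the same orbit types as $C$. Its points of the maximal type $(H)$ therefore form a compact set. Their quotient is a compact manifold with corners whose interior is $\R^d$. After rounding the corners it is a disk, by Alexander's theorem when $d=3$. Our ray ends transversally at a smooth boundary point of this disk, and the claim follows.

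We can thus write $C=\R\times\mu'$, for a $G$-vector bundle $\mu'$ over $G/H$, so that $e$ maps $\{h\}\times G/H$ onto $\{h\}\times G/H$ for $h\geq5/4$. The normal derivative of $e$ gives a smooth family of $G$-bundle isomorphisms $\mu\to\mu'$, covering equivariant diffeomorphisms of $G/H$. Extend the part of this family with $h\geq3/2$ to all $h\in\R$, and use it to change the identification. We get $C=\R\times\mu$, where $e$ induces the identity on $[3/2,\infty)\times G/H$ and on its normal bundle. By the uniqueness of invariant tubular neighborhoods, we may assume further that $e$ is the inclusion on a neighborhood $N$ of $[2,\infty)\times G/H$.

\textit{Step III.} There is an equivariant diffeomorphism $\alpha$ of $\R\times\mu$ which is the identity for $h\leq3/2$ and sends $[2,\infty)\times\mu$ into $N$. To obtain it, first move $\{h\geq2\}$ onto $\{h\geq2+|w|^2\}$ in the $h$-direction, and then multiply $w$ by a sufficiently small positive function of $h$. The map $e\alpha e^{-1}$ extends by the identity to a diffeomorphism of $C$. Writing $\Theta:=(2,\infty)\times\mu$, we conclude that
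\[
C\setminus e(\Theta)\ \cong\ C\setminus e(\alpha(\Theta))\ =\ C\setminus\alpha(\Theta)\ \cong\ C\setminus\Theta\ =\ (-\infty,2]\times\mu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
\textit{Step I.} Approximate an invariant defining function of $W$ by an invariant polynomial. After a small equivariant isotopy supported away from $A$, we may assume that $\partial W$ is a polynomial wall. Apply Lemma \ref{lem:cut} to the arrangement formed by $\partial W$ and the walls of $A$, with $O=\Int W$. All the resulting walls other than those of $A$ are polynomial. The set $O'$ is equivariantly diffeomorphic to $\Int W$ and, by $(\ast)$, it meets every component of every $(X\setminus A)^H$.

We claim that the cells outside $O'$ can be numbered $C_1,\dots,C_r$, and points $c_i\notin A$ chosen, so that:
\begin{itemize}
\item[$(a)$] $c_i$ lies on exactly one wall, with $C_i$ on one side and $O'\cup C_1\cup\dots\cup C_{i-1}$ on the other;
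\item[$(b)$] $C_i$ has type $(G_{c_i})$.
\end{itemize}

Suppose that $C_1,\dots,C_{i-1}$ have been chosen. Among the remaining cells, take one whose type $(H)$ is maximal. Every remaining cell that meets $X^H$ then has type $(H)$. Join an $H$-fixed point of the chosen cell to $O'$ by a path in $(X\setminus A)^H$. The polynomial walls are jointly transverse to $X^H$, since their equations are invariant. We may therefore assume that the path crosses them transversally and one at a time.

Let $c_i$ be the crossing at which the path first enters $O'\cup C_1\cup\dots\cup C_{i-1}$, and let $C_i$ be the cell it leaves there. This cell has type $(H)$. The group $G_{c_i}$ contains $H$. It also preserves the sides of the wall, so it fixes points of $C_i$ and is conjugate to a subgroup of $H$. Thus $G_{c_i}=H$, and the claim is proved. By $(a)$, the orbits $Gc_i$ are distinct.

\textit{Step II.} Let $q$ be the product of the equations of the polynomial walls and of an invariant polynomial with zero set $A$. Put $\Lambda:=\bigcup_iGc_i$, and let $p:X\to E'$ be an equivariant polynomial map whose components generate the ideal of $\Lambda$. Define $X'\subset X\times E'$ as the Zariski closure of the graph of $p/q$ over $\{q\neq0\}$. It is a $G$-variety, equivariantly birational to $X$.

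The equation $q(x)z=p(x)$ holds on $X'$. Hence $X'\to X$ is biregular over $\{q\neq0\}$, and there are no points over $\{q=0\}\setminus\Lambda$. On a Zariski neighborhood of a point of $\Lambda$, the ideal of $\Lambda$ is generated by regular functions $q,y_1,\dots,y_k$ with independent differentials. These generators and the components of $p$ are regular linear combinations of each other. Over this neighborhood, $X'$ is therefore biregularly isomorphic to
\[
\{(x,u)\mid q(x)u_j=y_j(x)\text{ for }j=1,\dots,k\},
\]
which is nonsingular and in which $\{q\neq0\}$ is dense. Comparing with \eqref{eq:window}, we see that $X'$ is a nonsingular $G$-variety, obtained from the complement of the walls by adding the windows $\mu_i$ at the orbits $Gc_i$.

\textit{Step III.} Consider the open subsets
\[
X'_i:=O'\cup(C_1\cup\mu_1)\cup\dots\cup(C_i\cup\mu_i)
\]
of $X'$. By $(a)$, $X'_i$ is the union of the manifolds $X'_{i-1}\cup\mu_i$ and $C_i\cup\mu_i$ along their common boundary $\mu_i$. By $(b)$ and Lemma \ref{lem:half}, the second is $[0,\infty)\times\mu_i$. Attaching such an external collar to a $G$-manifold with boundary gives a manifold equivariantly diffeomorphic to its interior. Thus $X'_i\cong X'_{i-1}$, and
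\[
X'=X'_r\cong X'_0=O'\cong\Int W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition is necessary because anchored cobordism is reflexive. It is sufficient by Theorems \ref{thm:embed} and \ref{thm:domain}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:slice} and of its corollaries}

A \emph{stratum} of a $G$-manifold $J$ is the preimage of a connected component of some $J_{(H)}/G$. The slice type is constant on a stratum, and a compact $G$-manifold has finitely many strata.

\begin{proof}[Proof of Theorem \ref{thm:slice}]
\textit{Step I.} Condition (ii) of Definition \ref{def:anchored} holds as soon as every compact stratum of $J$ meets $\partial W$. Indeed, let $\Psi$ be a component of $J^H$. Choose $x\in\Psi$ whose orbit type is maximal among the points of $\Psi$, and let $\Psi_x\subset\Psi$ be the component of $J^{G_x}$ through $x$. All points of $\Psi_x$ have isotropy group $G_x$, so $G\Psi_x$ is a compact stratum. If this stratum meets the invariant set $\partial W$, then so does $\Psi$.

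\textit{Step II.} Start with $Z=W\times[0,1]$, with $W=W\times\{0\}$ and $W'=\emptyset$. Then $J$ is a copy of $W$. Suppose that a compact stratum $\Sigma$ of $J$ misses $\partial W$, and let $(H,V)$ be its slice type. By hypothesis, this is also the slice type of a stratum $\Sigma'$ meeting $\partial W$. In particular, $V^H\neq0$.

Choose disjoint tubes $G\times_HD(V)$ in $\Int J$ about an orbit of $\Sigma$ and an orbit of $\Sigma'$, where $D(V)$ is the unit disk. Attach the handle $G\times_H(D(V)\times[0,1])$ to $Z$ along them. In $J$, the two tubes are replaced by the neck $G\times_H(\partial D(V)\times[0,1])$, and no new slice type appears.

The strata $\Sigma$ and $\Sigma'$ merge into one. Its quotient is the connected sum of $\Sigma'/G$ with the closed connected manifold $\Sigma/G$, and it meets $\partial W$. Any other stratum meeting the neck has a smaller orbit type. Since $V^H\neq0$, it has points of type $(H)$ in its closure, so it is not compact. The strata missing the neck are unchanged.

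The number of compact strata missing $\partial W$ has therefore dropped. After finitely many such steps, Step I shows that $W$ is anchored cobordant to the empty set.

For the second assertion, necessity was observed in the first section. Conversely, if the given manifold is $\Int W$, then each slice type occurs in a collar of $\partial W$, and hence on $\partial W$. Theorem \ref{thm:main} now provides a model.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
The manifold $\Int W\times\R$ is the interior of $W\times[0,1]$, and its slice types are constant along the lines $\{x\}\times\R$. Theorem \ref{thm:slice} gives (i).

For (ii), remove one orbit from each stratum. What remains is the interior of the complement of disjoint open tubes about these orbits. A stratum consisting of one orbit has disappeared, and every other stratum meets the boundary of one of the tubes. Theorem \ref{thm:slice} applies again.
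\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
If $G$ acts on a disk $D$ without fixed points, take an algebraic model of $\Int D\times\R$.

The converse is the known direction; compare \cite{PR}. A variety as in the statement is the interior of a compact contractible $G$-manifold $W$ without fixed points. The product $W\times[0,1]^6$ is contractible, has dimension at least $6$, and has simply connected boundary. By the $h$-cobordism theorem it is a disk.
\end{proof}


\end{document}
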